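# Fibered knots with maximal Thurston–Bennequin number 2g − 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which hyperbolic fibered knots in the 3–sphere attain Bennequin's bound $\operatorname{tb}\le 2g-1$. A knot of this kind attains the bound if and only if it is strongly quasipositive and every regular closed orbit of its pseudo–Anosov flow has nonnegative rotation number. In particular, a knot attaining the bound has fractional Dehn twist coefficient at most $1/(2g-1)$. We also verify a conjecture of Lidman and Sivek for hyperbolic L–space knots whose monodromy has no interior singularities.

## 1 Introduction

Let $K$ be a knot type of genus $g$. By Bennequin's inequality [1], its transverse representatives in $(S^3,\xi_{st})$ satisfy $\operatorname{sl}\le 2g-1$, and its Legendrian representatives satisfy $\operatorname{tb}+|\operatorname{rot}|\le 2g-1$. For fibered knots the first bound is well understood. Hedden [14] showed that it is attained exactly when $K$ is strongly quasipositive, or equivalently when the open book of $K$ supports $\xi_{st}$. Etnyre and Van Horn-Morris [8] showed that a transverse representative attaining it is the binding.

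The corresponding problem for the maximal Thurston–Bennequin number $\overline{\operatorname{tb}}(K)$ has remained open. Strong quasipositivity is necessary for $\overline{\operatorname{tb}}(K)=2g-1$, but it is not sufficient: the cable of the trefoil studied by Etnyre and Honda [7] has $g=4$ and $\overline{\operatorname{tb}}=6$. Equality is known for families with special presentations, such as positive knots [26] and Berge knots [21, Proposition 3.6]. Lidman and Sivek conjectured that it holds for all L–space knots [21, Conjecture 1.19].

In this paper we solve the problem for hyperbolic fibered knots, in terms of the monodromy. The exterior of such a knot carries the suspension flow of a pseudo–Anosov map. The plane field tangent to the fibers has a preferred trivialization, described in Section 2. A closed orbit $\gamma$ is *regular* if it is neither singular nor on the boundary. Its *rotation number* $\rho(\gamma)\in\frac12\mathbb Z$ counts the counterclockwise turns of the unstable direction along $\gamma$, relative to this trivialization.

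**Theorem 1.1.** *Let $K\subset S^3$ be a hyperbolic fibered knot of genus $g$. Then $\overline{\operatorname{tb}}(K)=2g-1$ if and only if $K$ is strongly quasipositive and $\rho(\gamma)\ge 0$ for every regular closed orbit $\gamma$.*

Recall that the fractional Dehn twist coefficient $c(K)$ of a fibered knot in $S^3$ is at most $1/2$; see [20]. Looking at orbits near the knot gives a bound that improves with the genus.

**Corollary 1.2.** *If $K$ is hyperbolic and fibered and $\overline{\operatorname{tb}}(K)=2g-1$, then $c(K)\le 1/(2g-1)$.*

This applies, for instance, to all hyperbolic positive braid knots and all hyperbolic Berge knots with a positive lens space surgery. In the other direction, Theorem 1.1 produces Legendrian representatives without using a diagram.

**Corollary 1.3.** *Let $K$ be hyperbolic, fibered and strongly quasipositive. If the invariant foliations of its monodromy have no interior singularities, then $\overline{\operatorname{tb}}(K)=2g-1$. In particular, the Lidman–Sivek conjecture holds for L–space knots with such monodromy.*

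**Remarks 1.4.**

**(a)** We do not prove the Lidman–Sivek conjecture in general. For a hyperbolic L–space knot, Theorem 1.1 makes it equivalent to the nonnegativity of $\rho$, a condition involving no contact geometry. Satellite knots are not treated here.

**(b)** The sufficiency of the condition rests on the classical fact that a line field turning monotonically along a flow spans a contact structure with that flow; compare [4, 12]. We combine this with Conley's $\varepsilon$–chains [3] and Sullivan's construction of closed forms from closed transversals [25]. Contact structures and foliations *transverse* to pseudo–Anosov flows are studied by Massoni and Zung [22].

**(c)** For necessity we follow a convex fiber through a sequence of bypasses, as in Etnyre–Honda [6] and Honda–Kazez–Matić [18]. The new ingredient is that each region of such a fiber has a preferred end in the universal cover. We find these ends by applying the transverse theory to both orientations of the Legendrian knot.

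The paper is organized as follows. Section 2 defines rotation numbers and collects the results we quote. In Section 3 we construct a Legendrian knot with $\operatorname{tb}=2g-1$ under the hypotheses of Theorem 1.1. In Section 4 we start from such a knot and find the preferred ends. In Section 5 we use them to bound rotation numbers, and we prove Theorem 1.1 and its corollaries.

## 2 Preliminaries

We need three ingredients:

- a description of rotation numbers as translation numbers at infinity;
- the effect of a bypass on a dividing set;
- the properties of fibered transverse knots attaining Bennequin's bound.

Throughout, $K$ is a hyperbolic fibered knot with exterior $E$, fibration $\theta\colon E\to\mathbb R/2\pi\mathbb Z$ and fiber $F$. We write $\mu$ for the meridian and $\lambda=\partial F$ for the longitude, and we set
$$n=2g-1,\qquad \delta=\lambda+n\mu,\qquad G=\pi_1(E).$$
The fibration induces a homomorphism $\deg\colon G\to\mathbb Z$ with $\deg\mu=1$.

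### 2.1 Rotation numbers

Since $H^2(E)=0$, there is a nowhere zero vector field $\tau$ tangent to the fibers. The tangent vector to the boundary of the fibers makes $\chi(F)=-n$ counterclockwise turns relative to $\tau$ along $\lambda$. The homotopy class of $\tau$ can be changed by any element of $H^1(E)\cong\mathbb Z$. We fix it by requiring that the boundary tangent makes one turn along $\mu$, or equivalently no turns along $\delta$. This is the trivialization used to define $\rho$.

The universal cover $\widetilde F$ compactifies to a closed disk. The boundary circle $\mathbb S$ of this disk consists of the lines of $\partial\widetilde F$ and a Cantor set of points at infinity. We orient $\mathbb S$ **clockwise** and identify it with $\mathbb R/\mathbb Z$.

A flow transverse to the fibers and tangent to $\partial E$ identifies $\widetilde E$ with $\widetilde F\times\mathbb R$. The deck group $G$ then acts on $\widetilde F$ and on $\mathbb S$. The action on the points at infinity does not depend on the flow.

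Two lifts of this action to $\mathbb R$ differ by an integer multiple of $\deg$. Hence at most one lift gives $\delta$ translation number zero. We write $\operatorname{tr}$ for translation numbers.

**Lemma 2.1.** *There is a lift with $\operatorname{tr}(\delta)=0$. It satisfies $\operatorname{tr}(\mu)=1$ and $\operatorname{tr}(\lambda)=-n$. If $w\in G$ is represented by a regular closed orbit $\gamma$, then $\operatorname{tr}(w)=\rho(\gamma)$.*

*Proof.* Choose a continuous family of hyperbolic metrics with geodesic boundary on the fibers. Following the geodesic in the direction of $\tau$ defines an equivariant map $\operatorname{int}\widetilde E\to\mathbb S$. Lift it to $\Theta\colon\operatorname{int}\widetilde E\to\mathbb R$, and lift the action so that $\Theta$ is equivariant.

Suppose that $w$ fixes $e\in\mathbb S$. Then $\operatorname{tr}(w)$ counts the clockwise turns of $\tau$ relative to the geodesic ray toward $e$, along a loop representing $w$. Equivalently, it counts the counterclockwise turns of that ray relative to $\tau$. Taking $e$ to be an end of a boundary line gives the values on $\mu$ and $\lambda$.

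For a closed orbit, take $e$ to be an end of its unstable leaf, passing to $w^2$ if necessary. We may replace the geodesic rays by the unstable rays, because the space of embedded arcs joining a given interior point of a disk to a given boundary point is contractible. The count is then $\rho(\gamma)$. ∎

### 2.2 Convex surfaces

We use convex surface theory as in [11, 15]. A *region* of a dividing set is the closure of a component of its complement. Regions are positive or negative. The endpoints of the dividing set cut the boundary of the surface into *boundary intervals*.

We use the following three facts.

1. A convex surface other than a sphere in a tight contact manifold has no contractible closed dividing curve (Giroux's criterion).
2. A product layer between two convex surfaces with Legendrian boundary, standard along its vertical boundary, is obtained by finitely many bypass attachments [16, 17].
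3. Bypass attachments in disjoint disks commute.

A bypass changes the dividing set inside a disk. Viewed from the side on which it is attached, the disk contains three vertical chords $t_1b_1,t_2b_2,t_3b_3$, numbered from left to right, with the $t_i$ at the top. They are replaced by
$$t_1t_2,\qquad b_1t_3,\qquad b_2b_3. \tag{2.1}$$
Call the regions meeting the disk $U_0,V,U,V_1$, from left to right. Then (2.1) cuts $V$ and joins its lower part to $V_1$. It also cuts $U$ and joins its upper part to $U_0$. The picture is symmetric under a half turn, so we may give $V$ whichever sign we like.

Suppose that the surface is simply connected and has no closed dividing curves before or after the move. Then either the four regions are distinct, or the bypass is trivial and the dividing set changes by a compactly supported isotopy.

### 2.3 Bindings

**Theorem 2.2** ([14, 8, 9]). *A fibered knot of genus $g$ has a transverse representative with $\operatorname{sl}=2g-1$ in $(S^3,\xi_{st})$ if and only if it is strongly quasipositive, if and only if its open book supports $\xi_{st}$. Any such representative is the binding of an open book supporting $\xi_{st}$. The complement of the binding of a supporting open book is universally tight.*

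Any two Legendrian approximations of a transverse knot become isotopic after enough negative stabilizations [5]. A binding has standard approximations with $\operatorname{tb}=-l$ for all large $l$. In the exterior of such an approximation, a page can be made convex with dividing set consisting of $l$ boundary–parallel arcs, cutting off half–disks of one sign [8, 9].

## 3 From rotation numbers to Legendrian knots

**Proposition 3.1.** *If $K$ is strongly quasipositive and $\rho\ge0$ on all regular closed orbits, then $\overline{\operatorname{tb}}(K)=n$.*

We first build a contact structure on $S^3$ for which $K$ is Legendrian with $\operatorname{tb}=n$. We then show that it is tight.

### A contact structure tangent to the flow

Choose coordinates $(x,y,z)\in(\mathbb R/2\pi\mathbb Z)\times\mathbb R^2$ near $K=\{y=z=0\}$, and write $y+iz=re^{i\varphi}$. We choose them so that $\theta=\varphi+nx$ for $0<r\le1$. The curves $(y,z)=\text{const}$ then represent $\delta$. For the form
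$$\alpha_0=dz-y\,dx,$$
the knot $K$ is therefore Legendrian with $\operatorname{tb}=n$. We take $E$ to be the complement of $\{r<1/2\}$.

The vector field $W_0=\partial_x+\partial_\varphi$ lies in $\ker\alpha_0$ and is transverse to the fibers. Let $X_0$ be a nowhere zero vector field spanning the intersection of $\ker\alpha_0$ with the fibers. It is tangent to the tori $r=\text{const}$ exactly where $\cos\varphi=0$.

In general, let $W$ be positively transverse to the fibers and let $X$ be tangent to them. In coordinates $(p,q,t)$ with $W=\partial_t$, the two fields span the kernel of $\beta=-\sin\psi\,dp+\cos\psi\,dq$, where $\psi$ is the angle of $X$. We have
$$\beta\wedge d\beta=-\partial_t\psi\;dp\wedge dq\wedge dt .$$
So $W$ and $X$ span a positive contact structure exactly when $X$ turns strictly clockwise relative to the linearized flow of $W$.

In particular, the boundary tangent makes no turn relative to $X_0$ along $\delta$. It makes one counterclockwise turn along an orbit of $W_0$, which has class $\delta+\mu$. Hence $X_0$ is homotopic to $\tau$ on the collar $\{1/2\le r\le1\}$.

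Now open the pseudo–Anosov map along the unstable leaves of its singularities and of the puncture, by the derived–from–pseudo–Anosov construction [2]. This gives a smooth vector field $W$ on $E$, transverse to the fibers, with the following properties.

- It has a hyperbolic attractor $\Lambda$, and its return map $f$ is mixing on $\Lambda\cap F$.
- The components of $F\setminus\Lambda$ are open disks and one annulus containing $\partial F$.
- Every orbit outside $\Lambda$ comes from one of finitely many repelling closed orbits or from $\partial E$. Apart from these repelling sets, every orbit tends to $\Lambda$.
- All but finitely many closed orbits in $\Lambda$ correspond to regular closed orbits of the pseudo–Anosov flow. By the proof of Lemma 2.1, their unstable directions have the same rotation numbers.

We twist $W$ near the repelling closed orbits so that their rotation numbers are positive. We also insert an invariant collar at $\partial E$ and twist just outside it, so that $W=W_0$ on $\{1/2\le r\le1\}$. This collar replaces $\partial E$ as a repelling set. None of these changes affects $\Lambda$.

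Measure directions in the fibers by their clockwise angle from $\tau$, in full turns.

**Lemma 3.2.** *Suppose that $\rho\ge0$ on regular closed orbits. Then the increase of the angle of the unstable direction along orbit segments in $\Lambda$ is bounded above.*

*Proof.* By the specification property [19, Section 18.3], each segment is shadowed by part of a closed orbit whose remaining part has bounded length. We can require the remaining part to pass close to a fixed point of $\Lambda$ lying off the exceptional orbits. The closed orbit is then not exceptional, so the total increase along it is $-\rho\le0$. This differs from the increase along the segment by a bounded amount. ∎

**Lemma 3.3.** *Under the same hypothesis, there is a positive contact structure $\xi$ on $S^3$ which equals $\ker\alpha_0$ on $\{r\le3/4\}$. Away from $K$ it is spanned by $W$ and a nowhere zero field $X$ tangent to the fibers.*

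*Proof.* The linearized flow from $p\in F$ to $f(p)$ acts on real–valued angles by an increasing homeomorphism $A_p\colon\mathbb R\to\mathbb R$ commuting with integer translations. An *$\varepsilon$–chain* is a finite sequence $(p_i,a_i)$ with
$$a_0=0,\qquad d(p_{i+1},f(p_i))\le\varepsilon,\qquad a_{i+1}=A_{p_i}(a_i)+\varepsilon .$$
We claim that for small $\varepsilon$ the numbers $a_i$ are bounded above, uniformly over all chains.

Fix a small trapping neighborhood $O$ of $\Lambda\cap F$. Fix also a small neighborhood $O'$ of the repelling sets which is trapping for $f^{-1}$. For small $\varepsilon$, a chain spends an initial stretch in $O'$, then a bounded number of steps outside $O\cup O'$, and the rest of its time in $O$.

The repelling orbits and the collar have positive rotation. Hence a fixed number of steps in $O'$ always decreases the angle.

On $O$ there is a strictly invariant unstable cone field. For small $\varepsilon$, a direction which starts in this cone stays in it along a chain. The chain is shadowed by an orbit in $\Lambda$, and its angle stays within half a turn of a continuous lift of the unstable direction along that orbit. Lemma 3.2 therefore bounds its increase. Since the maps $A_p$ preserve order and commute with integer translations, starting from another direction changes the bound by at most one. This proves the claim.

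Let $v(p)$ be the supremum of the final angles of chains ending at $p$. It is bounded, and
$$v(q)\ge A_p(v(p))+\varepsilon\qquad\text{whenever } d(q,f(p))\le\varepsilon .$$
Using a fine partition of unity, choose a smooth function $u$ whose value at each point lies between the infimum and the supremum of $v$ on a small ball about that point. Uniform continuity gives
$$u(f(p))\ge A_p(u(p))+\varepsilon/2 .$$
Give $X$ the angle $u$ on $F$, and interpolate monotonically along the flow lines. We obtain a smooth field on $E$ which is homotopic to $\tau$ and turns strictly clockwise.

On the collar, the flow preserves $r$ and a flat metric on the fibers. There, strict clockwise turning is preserved by convex combinations of angle functions with coefficients depending on $r$. Since $X$ and $X_0$ are homotopic on the collar, we can arrange that $X=X_0$ for $r\le3/4$. We then extend by $W_0$ and $X_0$ toward $K$. ∎

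### Tightness

Write $\xi=\ker\alpha$, with $\alpha=\alpha_0$ on $\{r\le3/4\}$. Call a path *positive* if both $\alpha$ and $d\theta$ are positive along it. These conditions are open and convex, so corners of positive paths can be smoothed.

We shall also move the binding to the transverse knot $B=\{y=y_0,\ z=0\}$, with $y_0<0$. Put $\varphi'=\arg(y-y_0+iz)$.

**Lemma 3.4.** *Let $-s<y_0\le0$. Any two points of $\{r<s\}\setminus\{y=y_0,z=0\}$ are joined, in either order, by a path in this set on which $\alpha_0$ and $d\varphi'+n\,dx$ are positive.*

*Proof.* Consider a path in the $(y,z)$–plane that lies in $\{y\le0\}$ and has $\dot z>0$ wherever $y=0$. It lifts to a path of the required kind by taking $\dot x$ large. The total change in $x$ can then be prescribed modulo $2\pi$. Thus all points with $y<0$ can be joined to each other, and points with $y=0$ can be joined to them.

From a point with $y>0$, follow the straight segment to $(0,z')$, where $|z|<z'<s$, keeping $x$ fixed. Both $z$ and $\varphi'$ increase along it. So every point can be joined to $\{y<0\}$.

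The map $(x,y,z)\mapsto(-x,y,-z)$ reverses both forms, and gives paths in the opposite direction. ∎

**Lemma 3.5.** *Every point of $S^3\setminus K$ lies on a closed positive path.*

*Proof.* Let $\mathcal U$ be the set of endpoints of positive paths from a given point. It is open and nonempty.

Choose a vector field $Z$ with $\alpha(Z)>0$ and $d\theta(Z)>0$. The flows of $W+\varepsilon Z$ and $\pm X+\varepsilon Z$ follow positive paths. Letting $\varepsilon\to0$ and using openness, we see that $\mathcal U$ is invariant under the forward flow of $W$ and under the flow of $X$. By Lemma 3.4, it either contains $\{0<r<3/4\}$ or is disjoint from it. Its frontier in $S^3\setminus K$ is therefore a compact $X$–invariant subset of $\operatorname{int}E$.

This frontier misses $\Lambda$. That is clear if $\mathcal U$ misses the basin of $\Lambda$. Otherwise, forward invariance and mixing give $\Lambda\subset\overline{\mathcal U}$. For $q\in\Lambda$, take a short orbit segment ending at $q$. It is Legendrian and has $d\theta>0$, so a $C^1$–small perturbation with fixed endpoints makes it positive. Moving its initial point slightly into $\mathcal U$ shows that $q\in\mathcal U$.

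If the frontier were nonempty, the Poincaré–Bendixson theorem would give a closed orbit of $X$ in a fiber, disjoint from $\Lambda$. Such a curve is contractible or parallel to $\partial F$. It would bound a subsurface of Euler characteristic $1$ or $-n$, which is impossible because $X$ has no zeros. Hence $\mathcal U=S^3\setminus K$. ∎

*Proof of Proposition 3.1.* A closed positive path can be perturbed to be embedded. A thin tubular neighborhood of it supports a closed 2–form which is nonnegative on $\xi$ and on the fibers, and positive on both near the path. By Lemma 3.5, a finite sum of such forms is positive on $\xi$ and on the fibers outside $\{r<1/4\}$.

Choose $y_0<0$ close to zero. There is an open book $(B,\theta')$, isotopic to $(K,\theta)$, with $\theta'=\varphi'+nx$ on $\{r\le1/2\}$. We can take $\theta'$ to be $C^1$–close to $\theta$ on the supports of the forms just chosen. These forms then keep their positivity properties for $\theta'$.

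Let $r'=|y-y_0+iz|$. Add the closed form $b(r')\,dy\wedge dz$, where $b$ is a bump function which is positive near $B$ and supported in $\{y<0\}$. Cover the rest of $\{r\le1/4\}$ using the closed paths of Lemma 3.4. We obtain a closed 2–form $\omega$ on $S^3$ which is positive on $\xi$ and on the interiors of the pages of $\theta'$.

Write $\omega=d\beta$. Stokes' theorem gives $\int_B\beta>0$, so we may take $\beta$ positive along $B$. Let $\kappa(r')$ be nondecreasing, equal to $r'^2$ near $0$, and constant outside a very small tube about $B$. Set $\beta_C=\beta+C\kappa\,d\theta'$. Then
$$\beta_C\wedge d\beta_C=\beta\wedge\omega+C\bigl(\kappa\,d\theta'\wedge\omega+\beta\wedge d\kappa\wedge d\theta'\bigr).$$
The expression in parentheses is everywhere positive. So for large $C$, the form $\beta_C$ is a contact form supported by $(B,\theta')$. Moreover, $d\beta_C=\omega+C\,d\kappa\wedge d\theta'$ is still positive on $\xi$, because $B$ is positively transverse to $\xi$.

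Since $K$ is strongly quasipositive, $\ker\beta_C$ is isotopic to $\xi_{st}$. Thus $\beta_C$ is induced on the boundary of a star–shaped domain in $\mathbb R^4$. This domain is a weak symplectic filling of $\xi$. By the theorems of Eliashberg and Gromov (see [10]), $\xi$ is tight, and hence isotopic to $\xi_{st}$. The knot $K$ is Legendrian for $\xi$ with $\operatorname{tb}=n$. ∎

## 4 Preferred ends of regions

In this section and the next, $L\subset(S^3,\xi_{st})$ is a Legendrian representative of $K$ with $\operatorname{tb}(L)=n$. Bennequin's inequality gives $\operatorname{rot}(L)=0$. So the positive transverse push–offs of **both** $L$ and $-L$ have self–linking number $n$, and Theorem 2.2 applies to both.

### Convex fibers

Identify $E$ with the complement of a standard neighborhood of $L$. Its boundary has two dividing curves of class $\delta$, and we rule it by curves of class $\lambda$. Make $F$ convex, with a ruling curve as boundary. Its dividing set $\Gamma_0$ has $n$ arcs, and possibly closed curves.

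Cut $E$ along $F$ and decompose the result into $m\ge1$ bypass attachments. Repeating this in the infinite cyclic cover gives dividing sets $\Gamma_i$ on $F$, for $i\ge0$. We absorb isotopies into the product structure, so that $\Gamma_{i+1}$ is obtained from $\Gamma_i$ by (2.1) in a disk $D_i$. The endpoints of the $\Gamma_i$ are independent of $i$. For the resulting action of $G$ on $\widetilde F$ we have
$$w(\widetilde\Gamma_i)=\widetilde\Gamma_{i+m\deg w}\qquad(\deg w\ge0). \tag{4.1}$$
We may assume that $\delta$ fixes its boundary line pointwise.

For each sign $\epsilon$ we also use an enlargement of $F$. Stabilize $L$ a total of $n+l$ times, always with the same sign, where $l$ is large. Let $E'\supset E$ be the exterior of the result. By Section 2.3, $E'$ is universally tight. It contains a convex fiber $P$ whose dividing set cuts off $l$ half–disks of one sign.

The layer between $\partial E$ and $\partial E'$ consists of basic slices of one sign, so it has the linear rotative model of [15]. In this model $F$ extends across an annulus $A$ to a convex fiber $\Sigma=F\cup A$ of $E'$. The dividing set of $A$ consists of $n+l$ boundary–parallel arcs, which cap off all boundary intervals of one sign $\epsilon$. Changing the sign of the stabilizations changes $\epsilon$. We call $\Sigma$ the *$\epsilon$–enlargement* of $F$.

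**Lemma 4.1.** *Every region of $\Gamma_i$ is an annulus whose core is essential and not parallel to $\partial F$.*

*Proof.* A disk region of sign $\epsilon$ would give a contractible closed dividing curve in the $\epsilon$–enlargement. So there are no disk regions of either sign. The Euler characteristics of the regions add up to $\chi(F)+n=0$, so all regions are annuli. Their cores are essential by Giroux's criterion.

Cutting $F$ along the dividing arcs therefore gives a union of annuli, which we call *bands*. Each band is a stack of parallel regions, separated by closed dividing curves. Each of its boundary circles consists of dividing arcs and boundary intervals. If a band were parallel to $\partial F$, some dividing arc would be boundary–parallel, and there would be a disk region. ∎

Thus each region of $\widetilde\Gamma_i$ has two ends. We call a lift of a band a *strip*. Distinct strips have distinct points at infinity.

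A *move of time $i$* is a pair consisting of $i$ and a lift of $D_i$. A finite set $T$ of moves of times $\ge j$ is *$j$–closed* if, together with any move, it contains all earlier moves of times $\ge j$ whose disks meet the disk of that move. Every finite set of such moves lies in a $j$–closed one.

Performing the moves of $T$ in order changes $\widetilde\Gamma_j$ to a dividing set $\Gamma_j(T)$. Since disjoint bypasses commute, $\Gamma_j(T)$ is realized by a convex surface in the universal cover. In particular, it has no closed curves. Given $i\ge j$ and a compact set, we can choose $T$, consisting of moves of times less than $i$, so that $\Gamma_j(T)=\widetilde\Gamma_i$ on that compact set.

**Definition 4.2.** A choice of one end of each region of $\widetilde\Gamma_j$ is *persistent* if, for every $j$–closed $T$, each region of $\Gamma_j(T)$ has exactly one chosen end.

A *cross–cut* of a region is a properly embedded arc in it. In the universal cover a cross–cut separates its region. Given a persistent choice, we coorient each cross–cut by an *arrow* pointing toward the chosen end.

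In each band of $\Gamma_j$, fix an arc joining boundary intervals on its two boundary circles and meeting each region of the band in one cross–cut. The lifts of these arcs are the *gates of time $j$*. The *$\epsilon$–flux* through an oriented gate is the number of its cross–cuts of sign $\epsilon$ whose arrows point to its right.

**Proposition 4.3.**

1. *For each $j\ge0$ there is a unique persistent choice for $\widetilde\Gamma_j$.*
2. *Let $a$ be a gate of time $m$. Let $T$ be a sufficiently large $0$–closed set of moves of times less than $m$. Then, for each sign, the flux through $a$ in $\Gamma_0(T)$ equals the flux through $a$ in $\widetilde\Gamma_m$.*

Existence can be proved one sign at a time. We fix $\epsilon$ and work in the $\epsilon$–enlargement.

### Starting from a page

By Lemma 4.1, the part of $\Sigma$ of sign $\epsilon$ has Euler characteristic $l$. Comparing relative Euler classes shows that the half–disks of $P$ have sign $\epsilon$.

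In the infinite cyclic cover of $E'$, choose a lift of $P$ below $\Sigma$. Decompose the layer between them into bypasses, and give these the times $-k,\dots,-1$. Together with the bypasses of nonnegative time, they form a sequence starting from the dividing set of $P$. For a $(-k)$–closed set $S$, let $\Gamma(S)$ be the resulting dividing set on $\widetilde\Sigma$. It has no closed curves, since $E'$ is universally tight.

**Lemma 4.4.** *Every $\epsilon$–region of $\Gamma(S)$ is a compact disk containing exactly one boundary interval.*

*Proof.* This holds for $S=\emptyset$. Perform a move in which $V$ has sign $\epsilon$.

If $V_1\ne V$, the upper part of $V$ becomes a region. It must contain the boundary interval of $V$, since otherwise it would be bounded by a closed dividing curve. The lower part has no boundary interval, and is added to $V_1$.

If $V_1=V$, the right side of the disk belongs to the upper part of $V$, since otherwise the move would create a closed curve. The two parts are then reassembled into one disk. ∎

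In $\Gamma(S)$ we let arrows point toward this boundary interval. Extend the gates of time $j$ disjointly across $A$, so that they separate $\widetilde\Sigma$ and acquire no further cross–cuts of sign $\epsilon$.

Fix a metric on $\Sigma$, and a number $R$ greater than the diameters of all lifted disks of times less than $j$. Say that $S$ is *neutral* at a gate $a$ of time $j$ if the following holds. Among the moves whose disks meet the $R$–neighborhood of $a$, the set $S$ contains exactly those of times less than $j$. Then $\Gamma(S)$ agrees with the dividing set of time $j$ near $a$.

Two sets neutral at $a$ can be *spliced*: take the moves of the first that lie to the left of $a$ or meet it, and the moves of the second that lie to the right. By the choice of $R$, the result is again $(-k)$–closed and neutral at $a$.

Number the $\epsilon$–cross–cuts on $a$ in order. Define the *weight* of $S$ at $a$ to be the sum of the numbers of those whose arrows point to the right.

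**Lemma 4.5.**

1. *All sets neutral at $a$ give the same $\epsilon$–flux through $a$.*
2. *Suppose that $S$ and $S'$ are neutral at $a$, and that $S'$ is obtained by adding one move to $S$. Then either the arrows on $a$ are unchanged, or the weight strictly increases.*

*Proof.* Cut the $\epsilon$–regions along $a$, and consider a piece adjacent to $a$. If it contains a boundary interval, all of its arrows on $a$ point into it. Otherwise exactly one points out of it.

So the number of arrows pointing right depends only on the dividing set to the left of $a$. The number pointing left depends only on the dividing set to the right. Their sum is fixed, and splicing shows that both are constant. This proves (1).

For (2), look at the cases in the proof of Lemma 4.4. Arrows outside the disk of the move can change only when $V_1=V$ and the boundary interval lies in the lower part of $V$. In that case, the arrows that change are those on cross–cuts separating the right side of the disk from the top of the strip $V$.

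Take a simple path in the upper part of $V$ from the right side of the disk to the top of the strip. Choose it to cross each separating cross–cut on $a$ once and the others not at all. Close it up inside the disk by going down and then to the right. The lower part of $V$ lies to the right of this loop and reaches $\partial\widetilde\Sigma$. Hence the loop runs counterclockwise.

Before the move, the arrows in question follow the loop. They point to the right of $a$ where $a$ enters the enclosed disk, and to the left where it leaves. After the move they are reversed. Each entry precedes the corresponding exit, so the weight increases if the loop meets $a$. ∎

*Proof of Proposition 4.3.* For each band of $\Gamma_j$, take one gate $a$. Among the sets neutral at $a$, choose a set $S_a$ of maximal weight. Its arrows choose an end of each $\epsilon$–region of the strip. Extend these choices by the action of $\pi_1(F)$.

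Let $T$ be $j$–closed. Take a finite connected union of strips containing the disks of $T$. In each strip choose two gates, far out toward its two points at infinity. We can arrange that the half–planes beyond these gates are far from each other and from the disks of $T$. Call the part of these strips between the gates the *central part*.

Start with a $(-k)$–closed set of moves of times less than $j$ that contains all such moves near the central part and the gates. Beyond each gate, splice in the corresponding half of the appropriate translate of $S_a$. Call the result $S$. Then $S\cup T$ is $(-k)$–closed. Moreover, $S$ remains neutral at all the chosen gates as the moves of $T$ are added.

In $\Gamma(S)$, the $\epsilon$–regions of each chosen strip simply join corresponding cross–cuts on its two gates. Beyond the gates they are connected as in the two halves of $\Gamma(S_a)$. Thus both gates carry the arrows of $S_a$, and both have maximal weight. By Lemma 4.5(2), adding the moves of $T$ never changes these arrows.

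Cut $\Gamma(S\cup T)$ along the chosen gates. The $\epsilon$–pieces in the central part contain no boundary interval of $\widetilde\Sigma$. So each has exactly one outward arrow. This says that each $\epsilon$–region of $\Gamma_j(T)$ meeting the central part has exactly one chosen end. The other regions are unchanged. Doing this for both signs proves existence.

For uniqueness, observe the following consequence of persistence:
$$\text{in a nontrivial move, the chosen end of $V$ is in its upper part, and that of $U$ is in its lower part.} \tag{4.2}$$
Indeed, these parts become regions on their own.

Suppose that two persistent choices differ on a region $Q$. By (4.2), applied to both choices, the two ends of $Q$ lie in one region of $\Gamma_j(T)$ for every $T$. So no dividing arc of any $\Gamma_j(T)$ separates them.

On the other hand, the monodromy is pseudo–Anosov. By (4.1) and Lemma 4.1, some arc of $\Gamma_{j+qm}$ crosses the core of $Q$ essentially when $q$ is large. A lift of this arc separates the ends of $Q$, and it appears in some $\Gamma_j(T)$. This contradiction proves (1).

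For (2), carry out the construction of $S$ with $j=0$, taking the central part large enough to contain a large neighborhood of $a$ in $\widetilde F$. If $T$ and the initial set of moves are large enough, $S\cup T$ is neutral at the time–$m$ gate $a$. The arrows of $\Gamma_0(T)$ on $a$ are those of $\Gamma(S\cup T)$. The arrows of $\widetilde\Gamma_m$ on $a$ also come from a set neutral at $a$. The fluxes therefore agree by Lemma 4.5(1). ∎

## 5 Heights and the proof of the main theorem

### Heights

Consider a dividing set $\Gamma_j(T)$ with its chosen ends. The ends of its regions and the points of $\partial\widetilde F$ are cyclically ordered, clockwise. Ends of parallel regions count as different elements.

Unwrap this cyclic order to a linear order, and write $+1$ for one full turn. There is a weakly increasing map from this ordered set to the universal cover $\mathbb R$ of $\mathbb S$. We use it to identify lifts of boundary points with real numbers.

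The adjacency graph of the regions is a tree. We can therefore lift the chosen end of each region $Q$ to a *height* $h(Q)$ in such a way that
$$h(V)<h(U)<h(V)+1\qquad\text{whenever a negative region $V$ is adjacent to a positive region $U$.} \tag{5.1}$$
The heights are unique up to adding a common integer. For a point $u$ in the interior of a boundary interval of $Q$, define its lift $\hat u$ by
$$\hat u<h(Q)<\hat u+1 .$$

**Lemma 5.1.** *The heights of the chosen ends and the lifts $\hat u$ can be taken independent of $T$.*

*Proof.* Consider a nontrivial move with $V$ negative. By (4.2), the chosen ends of $V,V_1,U,U_0$ occur in this clockwise order. So
$$h(V)<h(V_1)<h(U)<h(U_0)<h(V)+1 .$$
The new adjacency between $V_1$ and $U_0$ therefore satisfies (5.1).

Everything attached to the upper part of $U$ lies, in the cyclic order, between the chosen ends of $V$ and $V_1$. In particular,
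$$h(V)\le h(V')\le h(V_1)\qquad\text{for each negative region $V'$ adjacent to the upper part of $U$.} \tag{5.2}$$
Likewise, everything attached to the lower part of $V$ lies between the chosen ends of $U$ and $U_0$.

On the two transferred parts, the move raises the height from $h(V)$ to $h(V_1)$ and from $h(U)$ to $h(U_0)$. In neither case does the height pass a lift of a boundary point of that part, or of a chosen end of a region attached only to that part. So all the defining inequalities are preserved. ∎

Let $a$ be a properly embedded arc from $u$ to $v$, transverse to the dividing set. The dividing set cuts it into cross–cuts $s_0,\dots,s_q$. Put $\sigma_i=1$ if the arrow on $s_i$ points to the left of $a$, and $\sigma_i=-1$ otherwise.

**Lemma 5.2.** *The lift $\hat v$ is determined by $\hat u$, the signs of $s_0$ and $s_q$, and the sum $\sum\sigma_i$.*

*Proof.* Suppose that $a$ forms an innermost bigon with a dividing curve, with $s_i$ as one side. By symmetry we may assume that the bigon is to the right of $a$, so $\sigma_i=1$.

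Removing the bigon replaces $s_{i-1},s_i,s_{i+1}$ by one cross–cut $s'$. The cross–cuts $s_{i-1},s_{i+1},s'$ cut out a compact piece of a region, and exactly one of their arrows points out of it. In each of the three cases $\sigma'=\sigma_{i-1}+\sigma_i+\sigma_{i+1}$.

We may thus assume that $a$ meets each dividing curve at most once. The regions $Q_0,\dots,Q_q$ along $a$ are then distinct, and $\sigma_i$ records the side of $a$ on which the chosen end of $Q_i$ lies. On each side, these ends occur in the order of their indices.

Parametrize $\mathbb S$ so that $u=0$ and $v=1/2$. Let $c_i$ be the midpoint of the component of $\mathbb R\setminus\frac12\mathbb Z$ containing $h(Q_i)$. The definitions give
$$c_0-\hat u=\tfrac12-\tfrac14\sigma_0,\qquad c_{i+1}-c_i=\pm\tfrac12-\tfrac14(\sigma_i+\sigma_{i+1}),\qquad c_q-\hat v=\tfrac12+\tfrac14\sigma_q,$$
where the sign is $+$ if $Q_i$ is negative and $-$ otherwise. Adding these, we find that $\hat v-\hat u+\frac12\sum\sigma_i$ depends only on the signs of $Q_0$ and $Q_q$. ∎

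**Proposition 5.3.** *Let $\hat u$ denote the lifts defined by $\widetilde\Gamma_0$. For the lifted action of Lemma 2.1, we have $w\hat u=\widehat{wu}$ for all $w\in G$.*

*Proof.* We first show that $\widetilde\Gamma_0$ and $\widetilde\Gamma_m$ define the same lifts, up to a common integer. Any two boundary intervals can be connected by a finite chain of arcs of the following kinds:

- gates of time $m$;
- arcs parallel to a dividing arc of $\widetilde\Gamma_m$;
- short arcs around an endpoint of a dividing arc.

Choose $T$ so large that $\Gamma_0(T)=\widetilde\Gamma_m$ near such a chain. For a gate, the sum $\sum\sigma_i$ is the same in both dividing sets, by Proposition 4.3(2). For the other two kinds, every cross–cut cuts off a compact piece of its region, so its arrow is forced. Lemmas 5.1 and 5.2 now give the claim.

By (4.1) and the uniqueness of persistent choices, each $w$ of degree $0$ or $1$ carries the chosen ends of $\widetilde\Gamma_0$ to those of $\widetilde\Gamma_{m\deg w}$. It therefore has a unique lift to $\mathbb R$ with $w\hat u=\widehat{wu}$ for all $u$. These elements generate $G$, so we obtain a lift of the whole action.

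Since $\delta$ fixes a boundary point $u$, its lift fixes $\hat u$. Thus $\operatorname{tr}(\delta)=0$, and this is the lift of Lemma 2.1. ∎

### Monotonicity

Fix a threshold, and call a negative region *low* if its height is at most the threshold.

**Lemma 5.4.** *Let $u,u'$ lie in negative boundary intervals. If they are joined by a path avoiding the low regions of $\widetilde\Gamma_0$, then the same is true for every $\Gamma_0(T)$.*

*Proof.* It suffices to consider one nontrivial move, with $V$ negative. Up to compactly supported isotopy, $V_1$ is the only negative region that gains points. If $V_1$ is not low, the old path still works.

If $V_1$ is low, then by (5.2) so is every negative region adjacent to the upper part of $U$, including $V$. The path can therefore enter or leave that part only through the lower part of $U$. We shorten the path so that it does not enter the upper part at all.

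The path now meets the disk of the move only in $U_0$ and in the lower part of $U$, so it can be pushed off the disk. Outside the disk no height decreases. ∎

*Proof of Theorem 1.1.* One implication is Proposition 3.1. For the other, suppose that $\overline{\operatorname{tb}}(K)=n$. Then $K$ is strongly quasipositive by Theorem 2.2.

Let $\gamma$ be a regular closed orbit, and let $w\in G$ represent $\gamma$ traversed twice. Then $\deg w>0$, and $w$ fixes the four points of $\mathbb S$ at which the stable and unstable leaves of a lift of $\gamma$ end. Choose points $u,v,u',v'$ in negative boundary intervals, one in each of the four complementary arcs, in cyclic order. For every $N$, the pair $w^Nv,\,w^Nv'$ links the pair $u,u'$.

Choose paths in $\widetilde F$ from $u$ to $u'$ and from $v$ to $v'$, each crossing $\widetilde\Gamma_0$ at most $C$ times. Heights of adjacent regions differ by less than one. So all regions along the first path have height greater than $\hat u-C$. Take $\hat u-C$ as the threshold.

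Given $N\ge1$, choose $T$ so that $\Gamma_0(T)$ agrees with $w^N(\widetilde\Gamma_0)$ near the $w^N$–image of the second path. By Lemma 5.1 and Proposition 5.3, every region of $\Gamma_0(T)$ along this image has height less than $w^N\hat v+C+1$.

Lemma 5.4 gives a path from $u$ to $u'$ avoiding the low regions of $\Gamma_0(T)$. It crosses the image path in some region $Q$. If $Q$ is negative, it is not low. If $Q$ is positive, it is adjacent to a negative region on the path from $u$ to $u'$. That region is not low, and it has smaller height than $Q$ by (5.1). In both cases
$$\hat u-C<h(Q)<w^N\hat v+C+1 .$$
Thus the sequence $w^N\hat v$ is bounded below, and $\operatorname{tr}(w)\ge0$. Lemma 2.1 gives $\rho(\gamma)\ge0$. ∎

*Proof of Corollary 1.2.* By Theorem 1.1 and Lemma 3.2, every closed orbit in $\Lambda$ has nonnegative rotation number. This includes the closed orbits on the leaves bounding the component of $E\setminus\Lambda$ that contains $\partial E$. They are freely homotopic to a class $q\mu+p\lambda$ with $q>0$ and $p/q=c(K)$. By Lemma 2.1 and its proof, their rotation number is $q-np$. Hence $c(K)\le1/n$. ∎

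*Proof of Corollary 1.3.* In the absence of interior singularities, the unstable line field is defined on all of $E$. Its turning relative to $\tau$ defines a homomorphism $H_1(E)\to\frac12\mathbb Z$, which agrees with $\rho$ on regular closed orbits. Evaluating it on a closed orbit in $\partial E$ gives
$$\rho(\gamma)=\bigl(1-n\,c(K)\bigr)\deg\gamma .$$

The invariant foliations have $4g-2=2n$ prongs at the boundary, so $c(K)=e/2n$ for an integer $e$. If $|e|\ge2$, the suspended invariant lamination would remain essential in $S^3$, which is impossible [13]; see also [20]. So $\rho(\gamma)\ge\frac12\deg\gamma>0$, and Theorem 1.1 applies. The last assertion follows because L–space knots are fibered and strongly quasipositive [14, 23, 24]. ∎
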